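# Optimality of the Gaussian Copula for Differentially Private Synthetic Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaussian copulas are a common way to turn differentially private correlations into synthetic data. We show that no polynomial-time method preserves pairwise dependence better in the worst case. For median-split counts, Kendall's $\tau$ and binary correlations, a copula synthesizer has error at most $\kappa+o(1)$ on arbitrary data, where $\kappa=0.2105\ldots$. If one-way functions exist, no efficient private synthesizer achieves a smaller constant, however large a polynomial the sample size is. More generally, we determine the best polynomial-time error for every family of marginal queries of fixed order: it is the additive integrality gap of a semidefinite program. Earlier work showed that the error is bounded away from zero without identifying it. Our lower bounds rest on a witness-preserving form of the Unique Games Theorem, which we establish.

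*Keywords:* computational complexity; confidentiality; contingency tables; rank correlation; unique games.

## 1 Introduction

Data stewards often release synthetic records in place of confidential ones. The Gaussian copula is a natural model for this task. It is determined by margins and pairwise summaries, and it is easy to sample in high dimension.

Several authors have fitted the copula under differential privacy (DP). Li et al. (2014) perturb Kendall's $\tau$, and Asghar et al. (2020) perturb tables of binary indicators. Wang, Feldman and Reiter (2026) perturb counts of records above pairs of medians, derive posterior intervals for the copula correlations, and name synthetic data as a next step. Real data need not follow a Gaussian copula, so a steward must ask how much dependence such a synthesizer can lose, and whether a richer model would lose less.

The obstacle to doing better is computational. Low-order marginals can be preserved with vanishing error in time exponential in the number of variables (Barak et al., 2007). Polynomial time suffices if one releases answers instead of records (Dwork et al., 2015), accepts an average error criterion (Boedihardjo et al., 2021), or restricts the structure of the queries (Ghazi et al., 2026). However, Ullman and Vadhan (2020) prove that, if one-way functions exist, every efficient private synthesizer errs by some positive constant on a two-way marginal. To our knowledge, the optimal constant has remained unknown.

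We determine this limit. For pairwise correlations, it is attained by a Gaussian copula and equals $\kappa=0.2105\ldots$. The copula is also optimal at each level of negative dependence: it can turn a correlation $-\rho$ into $-(2/\pi)\arcsin\rho$, and no efficient private method can guarantee to keep more. For any finite family of queries of fixed order, on any finite alphabet, we identify the optimal error with an integrality gap.

These lower bounds do not follow from NP-hardness alone. The method of Ullman and Vadhan, which builds on Dwork et al. (2009), needs a *Levin reduction*, one that efficiently converts every good approximate solution into a witness. Optimal hardness for pairwise constraints comes from the Unique Games Theorem (OpenAI, 2026). That theorem concerns a decision problem, and its proof uses decoders only to bound the value of a game. We prove the Levin form. The game and the plan of its analysis are OpenAI's, and draw on Khot and Safra (2013) and Khot, Minzer and Safra (2017). We give a complete analysis in which each decoding step is an algorithm. From OpenAI's preprint we assume only one finite gadget, stated as Proposition 4.3.

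Section 2 collects background. Section 3 presents the synthesizers and states their optimality. Section 4 constructs the decoder, and Section 5 turns it into a disclosure attack that proves the lower bounds. Section 6 works out examples, and Section 7 discusses limitations.

## 2 Background

Sections 2.1 and 2.2 review the statistical setting. Section 2.3 states the results on constraint satisfaction that we use.

### 2.1 Gaussian Copula

In a Gaussian copula, each variable $X_j$ is a nondecreasing function of $Z_j$, where $Z\sim\mathcal N_p(0,R)$ and $R$ is a correlation matrix. Sheppard's formula gives $\mathbb E\,\mathrm{sign}(Z_j)\mathrm{sign}(Z_{j'})=g(R_{jj'})$, where $g(r)=(2/\pi)\arcsin r$. Define
$$\kappa=\max_{|r|\le1}|r-g(r)|=\sqrt{1-4/\pi^2}-\frac2\pi\arccos\frac2\pi=0.2105\ldots.$$
The maximum is attained at $\rho_*=\sqrt{1-4/\pi^2}$.

**Definition 2.1 (Measures of dependence).** For a dataset $D$ with rows $x_1,\dots,x_n$, let $c_{jj'}(D)$ be the average of $y_jy_{j'}$ over a list $Y(D)$ of vectors in $\{-1,0,1\}^p$. We consider three lists.

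- *Binary.* The data have entries $\pm1$, and $Y(D)$ lists the rows.
- *Median split.* In each column, replace the $\lceil n/2\rceil$ largest entries by $1$ and the others by $-1$, breaking ties by row index. Then list the rows.
- *Kendall.* List the vectors $\mathrm{sign}(x_i-x_{i'})$ for $i<i'$.

For even $n$, the median-split measure is $4t_{jj'}/n-1$, where $t_{jj'}$ is the count of Wang et al. (2026). Replacing one record changes each measure by at most $4/n$. For median splits this is their Theorem 3.1, and in the other cases it is immediate.

### 2.2 Differential Privacy

**Definition 2.2 (Dwork et al., 2006).** An algorithm $\mathcal A$ is $(\epsilon,\delta)$-DP if $\Pr(\mathcal A(D)\in E)\le e^\epsilon\Pr(\mathcal A(D')\in E)+\delta$ for all events $E$ and all $D,D'$ that differ in one record. When $\delta=0$, we write $\epsilon$-DP.

Adding Laplace noise with scale equal to the $\ell_1$-sensitivity divided by $\epsilon$ gives $\epsilon$-DP, and post-processing preserves DP. A *synthesizer* maps $D$ to a dataset $D^*$ with the same variables and at least two rows. It is *efficient* if it runs in time polynomial in $n$ and $p$. Drawing records from any efficiently fitted and sampled model is an example.

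All our lower bounds make the following assumption.

**Assumption A.** There are one-way functions secure against polynomial-size circuits. The sample size satisfies $p\le n\le p^{O(1)}$, and $\epsilon\le p^{o(1)}$.

We write $\mathrm{negl}$ for a quantity of order $p^{-\omega(1)}$. One-way functions yield digital signatures (Rompel, 1990). That is, an efficient algorithm given a verification key and signatures on messages of its choice has negligible probability of signing a new message.

### 2.3 Constraint Satisfaction

Let $\Gamma$ be a finite set of functions $[q]^k\to[-1,1]$ that is closed under negation. A *query* is a function $Q(x)=f(x_{j_1},\dots,x_{j_k})$ with $f\in\Gamma$. We extend $f$ multilinearly to the simplex $\mathcal S_q$ of distributions on $[q]$. For a list $Y$ of rows in $\mathcal S_q^p$, we write $Q(Y)$ for the average of $Q$ over the list. We identify $\mathcal S_2$ with $[-1,1]$.

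An *instance* $J$ is a distribution on queries, and $\mathrm{opt}(J)=\max_x\mathbb E_JQ(x)$. The basic semidefinite relaxation assigns a distribution to the variables of each query. It requires the first and second moments of their indicators to agree with one positive semidefinite moment matrix. Writing $\mathrm{sdp}(J)$ for its value, set
$$\alpha(\Gamma)=\sup_J\{\mathrm{sdp}(J)-\mathrm{opt}(J)\}.$$

For $F:[q]^\Sigma\to\mathcal S_q$ and a measure $\mu$ on $[q]$, let $F_S$ be the Efron–Stein components under $\mu^\Sigma$. The degree-$d$ influence of $\sigma\in\Sigma$ is $\sum_{S\ni\sigma,\,|S|\le d}\|F_S\|_2^2$. Influences are convex in $F$, are at most $1$, and sum to at most $d$.

**Definition 2.3 (Dictatorship test).** A $(c,s)$-*test* specifies, for each finite set $\Sigma$, a distribution on tuples $(f;z_1,\dots,z_k)$ with $f\in\Gamma$ and $z_i\in[q]^\Sigma$. It must have two properties.

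1. For every $\sigma$, $\mathbb Ef(z_1(\sigma),\dots,z_k(\sigma))\ge c$.
2. There are $\tau>0$, $d$, and a finite set $\mathcal M$ of measures on $[q]$, all independent of $\Sigma$, with the following property. If $\mathbb Ef(F(z_1),\dots,F(z_k))>s$, then $F$ has a degree-$d$ influence of at least $\tau$ under some $\mu\in\mathcal M$.

**Proposition 2.4.** Fix $\eta>0$.

(a) (Khot et al., 2007; Mossel et al., 2010.) Let $0<\rho<1$ and $f(x,x')=-xx'$. Draw the pairs $(z_1(\sigma),z_2(\sigma))$ independently, as uniform signs with correlation $-\rho$. This is a $(\rho,g(\rho)+\eta)$-test.

(b) (Raghavendra, 2008.) Every instance $J$ yields an $(\mathrm{sdp}(J)-\eta,\mathrm{opt}(J)+\eta)$-test.

(c) (Raghavendra and Steurer, 2009.) A polynomial-time algorithm finds, for every $J$, a row $x$ with $\mathbb E_JQ(x)\ge\mathrm{opt}(J)-\alpha(\Gamma)-\eta$.

## 3 Optimal Synthesizers

Section 3.1 describes the copula synthesizer, and Section 3.2 states that it cannot be improved. Section 3.3 treats general marginals.

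### 3.1 Fitting the Copula to Noisy Statistics

Fix a measure from Definition 2.1. The synthesizer has three steps.

1. Add independent Laplace noise of scale $4\binom p2/(n\epsilon)$ to each $c_{jj'}(D)$. Clip the results to $[-1,1]$, obtaining $\tilde c_{jj'}$.
2. Find a correlation matrix $\hat R$ minimizing $\max_{j<j'}|g(R_{jj'})-\tilde c_{jj'}|$.
3. Output $n$ draws from $\mathcal N_p(0,\hat R)$, or their signs in the binary case.

The two rank measures are unchanged if the output is then mapped to any continuous margins. The analysis is the hyperplane rounding of Goemans and Williamson (1995).

**Theorem 3.1.** *Let $\Delta=p^2\log p/(n\epsilon)+\sqrt{(\log p)/n}$. The synthesizer is efficient and $\epsilon$-DP. For every $D$, with probability $1-O(1/p)$,*
$$\max_{j<j'}|c_{jj'}(D^*)-c_{jj'}(D)|\le\min_R\max_{j<j'}|g(R_{jj'})-c_{jj'}(D)|+O(\Delta)\le\kappa+O(\Delta).$$
*If step 2 instead minimizes $\max|R_{jj'}-\tilde c_{jj'}|$, then with the same probability $c_{jj'}(D^*)=g(c_{jj'}(D))+O(\sqrt\Delta)$ for all pairs.*

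*Proof.* Privacy follows from step 1. Since $g$ is increasing, a bound on the objective in step 2 confines each $R_{jj'}$ to an interval. Bisection and semidefinite programming therefore solve that step to inverse-polynomial accuracy.

With the stated probability, all noise terms are $O(\Delta)$. Hoeffding's inequalities for means and U-statistics also give $c_{jj'}(D^*)=g(\hat R_{jj'})+O(\Delta)$. For median splits, we use that each column's split differs from its signs in $O(\sqrt{n\log p})$ rows. This proves the first inequality.

The average of $yy^\top$ over $Y(D)$ is positive semidefinite, with diagonal at most one. Raising its diagonal to one gives a correlation matrix with entries $c_{jj'}(D)$, which proves the second inequality. Under the alternative fit, this same matrix shows that $\hat R_{jj'}=c_{jj'}(D)+O(\Delta)$. Finally, $g$ is Hölder continuous with exponent $1/2$. ∎

Thus the error vanishes with $\Delta$ when the continuous copula model holds, and it is asymptotically at most $\kappa$ when the model fails.

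### 3.2 Optimality of the Copula

**Theorem 3.2.** *Suppose Assumption A holds. Fix a measure from Definition 2.1, $\rho\in(0,1)$ and $\gamma>0$. There is a joint distribution of a dataset $D$ and a weighting $J$ of the pairs $j\ne j'$ with the following property. For every efficient $(\epsilon,\delta)$-DP synthesizer, with probability at least $1-n\delta-\mathrm{negl}$,*
$$\mathbb E_J|c_{jj'}(D)+\rho|\le\gamma\qquad\text{and}\qquad\mathbb E_J\,c_{jj'}(D^*)\ge-g(\rho)-\gamma.$$
*In particular, for $\rho=\rho_*$, the maximum error is at least $\kappa-2\gamma$.*

Theorems 3.1 and 3.2 match both in the constant $\kappa$ and in the curve $g$. The upper bound uses pure DP and needs only $n\epsilon\gg p^2\log p$. The lower bound permits large $\epsilon$, any $\delta=o(1/n)$, and any polynomial $n$. We prove it in Section 5.

### 3.3 Marginals of Any Fixed Order

For data in $[q]^p$, define the $\Gamma$-*error* as $\max_Q|Q(D^*)-Q(D)|$, taken over all queries with distinct indices. For example, when $\Gamma$ consists of all indicator functions and their negatives, this is the largest total variation error of a $k$-way table.

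**Theorem 3.3.** *Fix $\Gamma$ and $\eta>0$.*

*(a) There is an efficient $\epsilon$-DP synthesizer whose $\Gamma$-error is at most $\alpha(\Gamma)+\eta$, with probability $1-O(1/p)$, whenever $n\epsilon\ge C_{\Gamma,\eta}\,p^k\log p$.*

*(b) Under Assumption A, there is a distribution of datasets on which every efficient $(\epsilon,\delta)$-DP synthesizer has $\Gamma$-error at least $\alpha(\Gamma)-\eta$, with probability at least $1-n\delta-\mathrm{negl}$.*

*Proof of (a).* We use multiplicative weights over queries, in the spirit of Gaboardi et al. (2014). Release all $O(p^k)$ answers with Laplace noise, and clip them to $[-1,1]$. With the stated probability, every noisy answer $\tilde Q$ is within $\eta/8$ of $Q(D)$.

In round $t$, let $J_t$ be the current distribution on queries. Since $\mathrm{opt}(J_t)\ge\mathbb E_{J_t}Q(D)$, Proposition 2.4(c) supplies a row $x_t$ with
$$\mathbb E_{J_t}\{Q(x_t)-\tilde Q\}\ge-\alpha(\Gamma)-3\eta/8.$$
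Update the weights using the losses $Q(x_t)-\tilde Q$. After $O(\eta^{-2}\log p)$ rounds, the average regret is at most $\eta/4$. The list $D^*$ of the rows $x_t$ then satisfies $Q(D^*)-Q(D)\ge-\alpha(\Gamma)-\eta$ for every $Q$. Closure under negation gives the other direction. ∎

This proof works with any additive approximation algorithm in place of Proposition 2.4(c). In particular, an efficient exact optimizer would give vanishing error, so part (b) requires a complexity assumption.

## 4 Decoding Unique Games

In this section we prove the Levin form of the Unique Games Theorem. Section 4.1 treats parallel repetition, Section 4.2 defines the game, and Section 4.3 constructs its decoder.

A *projection game* is a rational distribution on edges $(u,v,\pi)$ of a bipartite graph, where $\pi$ maps labels of $v$ to labels of $u$. The *value* of a labeling $(a,b)$ is $\Pr\{\pi(b(v))=a(u)\}$. In a *translation game*, all labels lie in a binary vector space $\Sigma$ and each $\pi$ is a translation. The game $G^{\otimes m}$ draws $m$ independent edges and tests all of them, with labels assigned to tuples of vertices.

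A $(c,s)$-*Levin reduction* consists of three polynomial-time algorithms. The first maps a Boolean circuit to an instance. The second maps any satisfying input of the circuit to a labeling of value at least $c$. The third maps any labeling of value at least $s$ to a satisfying input, with probability at least $1/2$. Inputs and values can be checked, so repeated trials amplify any constant success probability.

Our starting point is the PCP theorem in this form: for some $s_0<1$, there is a $(1,s_0)$-Levin reduction to 3SAT (see Ullman and Vadhan, 2020).

### 4.1 Decoding Parallel Repetition

The next lemma is an algorithmic version of the argument of Dinur and Steurer (2014).

**Lemma 4.1.** *Fix $m$ and the label sets. Given a projection game $G$ and a labeling of $G^{\otimes m}$ of value at least $\gamma$, a randomized polynomial-time algorithm finds a labeling of $G$ of expected value at least $1-10\sqrt{\log(1/\gamma)/m}$.*

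*Proof.* Let $\mathrm{col}(b)=\mathbb E_u\sum_\sigma\Pr\{\pi(b(v))=\sigma\mid u\}^2$. This is the probability that two independent edges at a random $u$ propose the same label. By Cauchy–Schwarz, $(a,b)$ has value at most $\mathrm{col}(b)^{1/2}$. Giving each $u$ its most likely proposal achieves value at least $\mathrm{col}(b)$.

Let $b_m$ be the given labeling. From $b_j$, obtain a labeling $b_j^v$ of $(j-1)$-tuples by fixing the first vertex to $v$ and deleting the first label. Let $b_{j-1}$ be the one with the largest collision probability. Write $c_j=\mathrm{col}(b_j)$, with $c_0=1$. Since $c_m\ge\gamma^2$, some $j$ has $c_j/c_{j-1}\ge1-\eta$, where $\eta=2\log(1/\gamma)/m$.

Let $\omega$ list vertices $u_2,\dots,u_j$ and a label for each. Give $\omega$ measure equal to the probability of its vertices. Draw edges at these vertices, with other endpoints $v_2,\dots,v_j$. Define $\sqrt{c_{j-1}}\,h_\omega(v,\sigma)$ as the probability that $b_j(v,v_2,\dots,v_j)$ has first label $\sigma$ and that its other labels project to those in $\omega$. Put $h_\omega(v)=\sum_\sigma h_\omega(v,\sigma)$. Then
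$$\int h_\omega(v)^2d\omega\le1,\qquad\int\mathbb E_u\sum_\sigma\mathbb E\{h_\omega(v,\pi^{-1}\sigma)\mid u\}^2d\omega=\frac{c_j}{c_{j-1}},$$
where a set in the second argument of $h_\omega$ denotes summation.

Draw a label $\Lambda_\omega(v)$ with probabilities proportional to $h_\omega(v,\cdot)$. For two independent edges $(u,v,\pi)$ and $(u,v',\pi')$ at a random $u$, set
$$N=\int h_\omega(v)h_\omega(v')\,\mathbb I\{\pi\Lambda_\omega(v)=\pi'\Lambda_\omega(v')\}\,d\omega\le1.$$
Jensen's inequality, applied to the square in the preceding display, gives $\mathbb EN\ge1-\eta$.

Now draw independent uniform points $(\omega,y)$ from the region $0<y<\max_vh_\omega(v)^2$. Give $v$ the label $\Lambda_\omega(v)$ from the first point with $y<h_\omega(v)^2$, or any label if $h_\omega(v)$ vanishes identically. This takes polynomial time: split the region into the polynomially many cells on which these inequalities are constant, and sample cells without replacement.

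Let $B=\int|h_\omega(v)^2-h_\omega(v')^2|\,d\omega$. By Cauchy–Schwarz, $B\le2\sqrt{2(1-N)}$. Consider the first point accepted by either $v$ or $v'$. It is accepted by both, and gives equal proposals, with probability at least
$$\frac{N-B}{1+B}\ge N-2B\ge1-7\sqrt{1-N}.$$
The expected collision probability is therefore at least $1-7\sqrt\eta$. ∎

**Lemma 4.2.** *For every $\xi\in(0,1/4)$, there is a $(1-\xi,1/2+\xi)$-Levin reduction to weighted systems of equations $x_1+x_2+x_3=b$ over $\mathbb F_2$.*

*Proof.* Apply the parity test of Håstad (2001, Section 5), with noise $\xi$, to the $m$-fold clause–variable game of the 3SAT instance. Long codes of a satisfying assignment have value $1-\xi$. Given tables of value at least $1/2+\xi$, the proof of his Lemma 5.2 gives a labeling of the repeated game of expected value at least $16\xi^3$. Each vertex samples a set according to the squared Fourier coefficients of its table, and then picks a random element of that set. The tables have constant size, so this is efficient. For large $m$, Lemma 4.1 then gives a clause–variable labeling of value at least $1-(1-s_0)/3$ with constant probability. Its variable labels satisfy at least an $s_0$ fraction of the clauses. ∎

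### 4.2 The Game

We use two finite-dimensional results. All vector spaces are over $\mathbb F_2$.

**Proposition 4.3 (OpenAI, 2026, latent alphabet gadget).** For every $\theta>0$, there is $r_*$ such that the following exist for all large $\ell$: a finite space $\mathcal V\supseteq K=\mathbb F_2^\ell$, a map $C:\mathcal V\to K$, and a rational distribution $\nu$ on $\mathcal V$. They satisfy:

1. $C(x+h)=C(x)+h$ for all $h\in K$.
2. $\Pr\{C(x+a)\ne C(x)\}\le\theta$ for independent uniform $x$ and $a\sim\nu$.
3. $\Pr_{a\sim\nu}(Sa\ne0)\ge1/8$ for every linear map $S$ on $\mathcal V$ with $\mathrm{rank}(S|_K)\ge r_*$.

A *slice* of $\mathrm{Hom}(X,K)$ is a coset of $\{N\in\mathrm{Hom}(X,K'):N|_Z=0\}$, for subspaces $Z\le X$ and $K'\le K$. Its *order* is $\dim Z+\mathrm{codim}\,K'$.

**Proposition 4.4 (Khot, Minzer and Safra, 2023, in the form of Ellis et al., 2022).** For every $\eta>0$, there are $r$ and $\alpha_0>0$, independent of $X$ and $K$, with the following property. Suppose $\mathcal F\subseteq\mathrm{Hom}(X,K)$ has density at most $\alpha_0$ in every slice of order at most $r$. Then adding a uniform rank-one map to a uniform element of $\mathcal F$ gives an element of $\mathcal F$ with probability at most $\eta$.

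Take a weighted system of equations. For an equation $e$, let $H_e\subset\mathbb F_2^3$ be its plane of solutions. For a tuple $U=(e_1,\dots,e_L)$, let $H_U=\prod_iH_{e_i}$. A *table* is an affine map $P:H_U\to\mathcal V$.

The nonzero linear functionals on the direction space of $H_e$ are exactly the three coordinates. Hence $P$ has a unique expansion $P(x)=c+\sum_iP_i(x_i)$ in which each $P_i$ is one of the following:

- zero;
- one coordinate of $x_i$ times a vector $w\ne0$;
- an affine map of rank two that vanishes at a fixed base point of $H_{e_i}$.

The *key* of $P$ records $c$ and an entry for each $i$. In the three cases, this entry is respectively empty, the name of the variable together with $w$, or the pair $(e_i,P_i)$. The vertices of the game are the keys, with $c$ taken modulo $K$.

Fix a decomposition $\mathcal V=K\oplus W$, and write $c=c_K+c_W$. A labeling $b$ of the vertices by $K$ defines $F_U(P)=b(\text{vertex of }P)+c_K$. Thus
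$$F_U(P+h)=F_U(P)+h\qquad(h\in K).\tag{1}$$

The game draws $L$ independent equations $U$, a uniform table $P$, a uniform affine function $l:H_U\to\mathbb F_2$, and $a\sim\nu$. It tests whether
$$F_U(P)=F_U(P+la).$$
The two sides use separate copies of the vertex set. For fixed parameters, this is a translation game of polynomial size.

An assignment satisfying weight $1-\xi$ of the equations gives a labeling as follows. Evaluate $c_W+\sum_iP_i$ at the assignment, reading a rank-two term as zero when its equation is violated, and apply $C$. If the assignment restricts to a point $x\in H_U$, then $F_U(P)=C(P(x))$. Since $P(x)$ is uniform, the labeling has value at least
$$1-L\xi-\theta.\tag{2}$$

### 4.3 The Decoder

**Proposition 4.5.** *Given $\theta$, take $\ell$ and then $L$ sufficiently large, independently of the system of equations. From any labeling of value at least $0.99$, a polynomial-time algorithm finds, with probability at least $1/2$, an assignment satisfying weight at least $0.7$ of the equations.*

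*Proof.* Homogenize $H_U$ to a vector space $X_U$ of dimension $2L+1$, with a coordinate $t$ such that $H_U=\{t=1\}$. Tables become elements of $\mathrm{Hom}(X_U,\mathcal V)$.

*Step 1: changing the noise.* The characters are $\chi_S(P)=(-1)^{\mathrm{tr}(PS)}$, for $S\in\mathrm{Hom}(\mathcal V,X_U)$. Adding $la$ acts on $\chi_S$ with eigenvalue $\Pr(Sa=0)\ge0$. The acceptance probability is thus a positive semidefinite form in the indicators of the level sets of $F_U$. Consequently, the labeling of one side passes with probability at least $0.99$ when used on both sides. We work with that labeling.

Let $w_0$ be the Fourier weight on maps $S$ with $\mathrm{rank}(S|_K)<r_*$, summed over level sets and averaged over $U$. Proposition 4.3 gives $0.99\le w_0+\frac78(1-w_0)$, so $w_0\ge0.92$. If $a$ is instead uniform in $K$, the eigenvalue is $2^{-\mathrm{rank}(S|_K)}$. This modified test therefore accepts with probability at least $4\eta$, where $\eta=2^{-r_*-3}$.

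*Step 2: large Fourier coefficients.* Take $r$ and $\alpha_0$ from Proposition 4.4. Require $2^{1-\ell}\le\eta$, $2^{r-\ell}\le\alpha_0/2$ and $L\ge\ell$. Within each coset of $\mathrm{Hom}(X_U,K)$, call $P$ *good* if its level set has density above $\alpha_0$ in some slice of order at most $r$ through $P$.

The points of a level set that are not good have density at most $\alpha_0$ in every such slice. In the modified test, $la$ is zero with probability at most $\eta$, and is otherwise uniform of rank one. Proposition 4.4 gives $4\eta\le2\Pr(P\text{ good})+2\eta$. Hence $P$ is good with probability at least $\eta$.

Fix a good $P$ and its slice, with subspaces $Z$ and $K'$. Expand the indicator of its level set as
$$2^{-\ell}\sum_{\varphi\in K^*}(-1)^{\varphi(F_U)+\varphi(F_U(P))}.$$
The functionals vanishing on $K'$ contribute at most $2^{r-\ell}\le\alpha_0/2$. So some $\varphi$ with $\varphi|_{K'}\ne0$ makes the mean of $(-1)^{\varphi(F_U)}$ on the slice at least $\alpha_0/2$ in absolute value. This mean is a sum of at most $2^{r\ell}$ Fourier coefficients of the function $N\mapsto(-1)^{\varphi(F_U(P+N))}$ on $\mathrm{Hom}(X_U,K')$. One of them has absolute value at least $\alpha_02^{-r\ell-1}$.

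The number of pairs $(K',\varphi)$ does not depend on $L$. Fix the most frequent pair and a decomposition $\mathcal V=K'\oplus W'$. Write $P=N+T$ accordingly, and set $f_{U,T}(N)=(-1)^{\varphi(F_U(N+T))}$. For uniform $T$,
$$\mathbb E_{U,T}\sum_\Phi\hat f_{U,T}(\Phi)^4\ge c_0,\tag{3}$$
where $\Phi$ ranges over $\mathrm{Hom}(K',X_U)$ and $c_0>0$ does not depend on $L$. The algorithm tries both sides' labelings and all pairs $(K',\varphi)$.

*Step 3: two consistent answers.* Take $L$ to be a cube, and let $\beta=L^{-2/3}$. Flag each position of $U$ independently with probability $\beta$. Form $O$ by replacing each flagged equation with the variable in a uniformly chosen one of its three slots. Define $H_O$ and $X_O$ as before, with a factor $\mathbb F_2$ for each variable. Let $\pi:X_U\to X_O$ be the projection.

Draw a uniform table $P_O=N_O+T_O$ on $H_O$. The key of $P_O\pi$ depends only on $(O,P_O)$. Therefore the function
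$$f_{O,T_O}(N_O)=f_{U,T_O\pi}(N_O\pi)$$
can be computed from $(O,T_O)$ alone.

Give one player $(U,T_O\pi)$ and another $(O,T_O)$. Each samples a frequency $\Phi$ according to the squared Fourier coefficients of its own function. It answers $\Phi h_0$, where $h_0\in K'$ is fixed with $\varphi(h_0)=1$. By (1), a nonzero coefficient satisfies $t(\Phi h)=\varphi(h)$ for all $h\in K'$. The answers thus lie in $H_U$ and $H_O$. They agree under $\pi$ if the sampled frequencies are $\Phi$ and $\pi\Phi$.

We claim that $P_O\pi$ is nearly uniform given $U$. Its value at the base point is uniform and independent of its $L$ linear parts. Those parts are independent, and each has $\chi^2$-divergence at most $\beta^2|\mathcal V|^2$ from uniform. The total divergence is at most $(1+\beta^2|\mathcal V|^2)^L-1$, which tends to zero. Take $L$ so large that the total variation distance is at most $c_0/4$.

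Consider the statistic
$$f_{U,T}(N)\sum_\Phi\hat f_{U,T}(\Phi)^3\chi_\Phi(N).$$
It is bounded by $1$ in absolute value, and by (3) its mean is at least $c_0$ for a uniform table. Evaluating it at $P_O\pi$ and averaging over $N_O$ gives
$$\mathbb E\sum_\Phi\hat f_{U,T_O\pi}(\Phi)^3\hat f_{O,T_O}(\pi\Phi)\ge c_0/2.$$
By Cauchy–Schwarz and $\sum\hat f^4\le1$, the players agree with probability at least
$$\mathbb E\sum_\Phi\hat f_{U,T_O\pi}(\Phi)^2\hat f_{O,T_O}(\pi\Phi)^2\ge c_0^2/4=:2\gamma.$$

*Step 4: recovering an assignment.* The equation–variable game draws an equation and a slot, and compares a solution of the equation with a bit for that variable. Choose $m$ so that Lemma 4.1 turns value $\gamma/2$ into expected value at least $0.95$.

Call a position *clean* if it is flagged and its variable has coefficient zero in $T_O$. Positions are clean independently with probability $\beta/|W'|$, and independently of the equations and slots. Since $L\beta\to\infty$, for large $L$ there are at least $m$ clean positions with probability at least $1-\gamma$. Let $I$ be the first $m$ of them.

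Sample and fix $T_O$, the flags, and all equations and slots outside $I$. The pairs in $I$ remain independent edges of the equation–variable game. The first player's input is now a function of the $m$ equations alone, because $T_O\pi$ does not involve their slots. The second player's input is a function of the $m$ variables alone.

Tabulate the players' answers on $I$ for all such inputs. There are polynomially many inputs, and each requires a Fourier transform of constant size. The result is a labeling of the $m$-fold game of expected value at least $\gamma$, counting zero when $I$ does not exist. With probability at least $\gamma/2$, its value is at least $\gamma/2$. Lemma 4.1 then gives value at least $0.9$ with probability at least $1/2$.

A violated equation loses at least one of its three slots, so the variable labels satisfy weight at least $0.7$. Repeat a constant number of times and keep the best assignment. ∎

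**Theorem 4.6.** *For every $\zeta\in(0,1/2)$, there is a $(1-\zeta,\zeta)$-Levin reduction to translation games over a fixed space $\Sigma$ with $|\Sigma|\ge1/\zeta$.*

*Proof.* Choose $m'$ so that Lemma 4.1 turns value $\zeta$ into expected value at least $0.995$. This choice does not depend on the label sets. Put $\theta=\zeta/(2m')$, choose $\ell\ge\log_2(1/\zeta)$ and $L$ by Proposition 4.5, and set $\xi=\min(\theta/L,0.1)$.

Apply Lemma 4.2, build the game of Section 4.2, and take its $m'$-fold product. By (2), a satisfying input gives value at least $1-\zeta$. To decode, apply Lemma 4.1, Proposition 4.5 and Lemma 4.2 in turn. Each succeeds with constant probability. ∎

## 5 From Decoding to Disclosure

We now prove the lower bounds. Section 5.1 builds the attack, and Section 5.2 applies it. As in Ullman and Vadhan (2020), each record encodes a signed message. The encoding is the long-code composition of Khot et al. (2007).

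### 5.1 The Attack

**Proposition 5.1.** *Suppose Assumption A holds, $\Gamma$ has a $(c,s)$-test, and $\eta\in(0,1)$. There is a random pair $(J,\Pi)$, where $J$ is a distribution on queries with distinct indices and $\Pi$ is a distribution on $[q]^p$, such that the following hold for large $p$.*

*(a) Every $x$ in the support of $\Pi$ has $\mathbb E_JQ(x)\ge c-\eta$.*

*(b) If an efficient $(\epsilon,\delta)$-DP algorithm maps $n$ independent draws from $\Pi$ to a list $Y$ in $\mathcal S_q^p$, then $\mathbb E_JQ(Y)\le s+\eta$ with probability at least $1-n\delta-\mathrm{negl}$.*

*(c) For the test of Proposition 2.4(a), $\mathbb E_J|\mathbb E_\Pi x_jx_{j'}+\rho|\le\eta$.*

*Proof.* Choose a small $\zeta$ and an integer $B$ satisfying
$$2k\zeta+\sqrt\zeta\le\eta/2,\qquad2\zeta\le\frac{\eta\tau^2}{16|\mathcal M|d},\qquad B\ge4k^2/\eta.$$
Generate signature keys with security parameter $\lambda$. Apply Theorem 4.6 to the circuit that verifies a $\lambda$-bit message and its signature.

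*The records.* Index columns by triples $(v,z,i)$, with $v$ a vertex, $z\in[q]^\Sigma$ and $i\in[B]$. There are polynomially many in $\lambda$. Take $\lambda=\lfloor p^{a_0}\rfloor$, with $a_0>0$ small enough that there are at most $p$ columns, and pad with constant columns.

To draw from $\Pi$, sign a uniform message and encode the result as a labeling $(a,b)$. Add one uniform element of $\Sigma$ to all labels, which preserves the set of satisfied edges. Then set
$$x(v,z,i)=z(b(v)).$$

*The queries.* Draw $u$ and then $k$ independent edges $(u,v_j,\pi_j)$. Independently draw $(f;z_1,\dots,z_k)$ from the test, and uniform $i_1,\dots,i_k\in[B]$. Apply $f$ to the columns $(v_j,z_j\circ\pi_j,i_j)$. Call this distribution $J_0$, and let $J$ be $J_0$ conditioned on the columns being distinct. The two differ by at most $k^2/B\le\eta/4$ in total variation.

When all $k$ edges are satisfied, the query equals $f(z_1(a(u)),\dots,z_k(a(u)))$. Hence $\mathbb E_{J_0}Q(x)\ge c-2k\zeta$, which proves (a).

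For (c), if both edges are satisfied, averaging the product of the two entries over the shift gives $|\Sigma|^{-1}\sum_\sigma z_1(\sigma)z_2(\sigma)$. This has mean $-\rho$ and variance at most $1/|\Sigma|\le\zeta$. The quantity in (c) is therefore at most $4\zeta+\sqrt\zeta$ under $J_0$, and at most $\eta$ under $J$.

*Extraction.* Suppose $\mathbb E_JQ(Y)>s+\eta$. Then some $y\in Y$ has $\mathbb E_{J_0}Q(y)>s+\eta/2$. Let $F_v(z)$ be the average of $y(v,z,i)$ over $i$, and put $F_u(z)=\mathbb E\{F_v(z\circ\pi)\mid u\}$. By multilinearity,
$$\mathbb E_{J_0}Q(y)=\mathbb E_u\,\mathbb E f(F_u(z_1),\dots,F_u(z_k)).$$
So with probability at least $\eta/4$ over $u$, the inner expectation exceeds $s$. For such $u$, some label $\sigma_u$ has influence at least $\tau$ on $F_u$ under a measure in $\mathcal M$. By convexity, for at least a $\tau/2$ fraction of the edges at $u$, the label $\pi^{-1}(\sigma_u)$ has influence at least $\tau/2$ on $F_v$.

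Each $v$ has at most $2|\mathcal M|d/\tau$ labels with influence at least $\tau/2$. Choose one at random, if there is one, and give each $u$ its best response. The expected value is at least $\eta\tau^2/(16|\mathcal M|d)\ge2\zeta$, so the value is at least $\zeta$ with probability at least $\zeta$. Theorem 4.6 now recovers a validly signed message. Trying every $y\in Y$ repeatedly, an efficient attack outputs such a message $\hat M$, except with negligible probability.

*Disclosure.* Let $M_1,\dots,M_n$ be the messages in the records. The whole experiment can be simulated with $n$ signing queries. By unforgeability, the attack outputs a signed message outside this list with negligible probability.

If record $i$ is replaced by an independent draw, the attack outputs $M_i$ with probability at most $2^{-\lambda}$. Differential privacy therefore gives $\Pr(\hat M=M_i)\le e^\epsilon2^{-\lambda}+\delta$. Summing over $i$,
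$$\Pr\{\mathbb E_JQ(Y)>s+\eta\}\le ne^\epsilon2^{-\lambda}+n\delta+\mathrm{negl}.$$
The first term is negligible under Assumption A. ∎

### 5.2 Proofs of the Lower Bounds

*Proof of Theorem 3.3(b).* Choose an instance whose gap is at least $\alpha(\Gamma)-\eta/5$. Apply Propositions 2.4(b) and 5.1 with $\eta/5$ in place of $\eta$. With the stated probability, $\mathbb E_J\{Q(D)-Q(D^*)\}\ge\alpha(\Gamma)-\eta$. ∎

*Proof of Theorem 3.2.* Apply Proposition 5.1 to the test of Proposition 2.4(a), with $\eta=\gamma/3$. Draw $x_1,\dots,x_n$ from $\Pi$. In the binary case, these form $D$. In the other cases, let row $i$ be $r_ix_i$, where the $r_i$ are independent and uniform on $\{\pm1,\dots,\pm2^p\}$.

The map from $(x_1,\dots,x_n)$ to $Y(D^*)$ is efficient and $(\epsilon,\delta)$-DP. Since $Q(Y(D^*))=-c_{jj'}(D^*)$, part (b) gives the second inequality of the theorem.

By part (c), the first inequality follows if every $c_{jj'}(D)$ is within $2\eta$ of $\mathbb E_\Pi x_jx_{j'}$. We check that this fails with negligible probability.

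- For binary data, this is Hoeffding's inequality and a union bound.
- For median splits, the signs in each column are independent fair coins. Except with negligible probability, every column's split agrees with its signs in all but $\eta n/4$ rows. Each $c_{jj'}(D)$ is then within $\eta$ of its binary counterpart.
- For Kendall's $\tau$, the $|r_i|$ are distinct except with negligible probability. When $|r_i|>|r_{i'}|$, the sign vector of the difference of the two rows is $\pm x_i$. Thus $c_{jj'}(D)$ is a weighted mean of the products $x_{ij}x_{ij'}$. Its weights are at most $2/n$ and are independent of the $x_i$, so Hoeffding's inequality applies again. ∎

## 6 Illustration Using Contingency Tables

We give three consequences under Assumption A.

*Median-split tables.* The best guarantee for the proportion of records above both medians is an error of $\kappa/4=0.0526\ldots$. In the hard datasets, the relevant proportions are near $0.057$. Every efficient private synthesizer inflates them, on average, to about $0.110$ or more.

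*Three-way interactions.* Let $\Gamma=\{\pm x_1x_2x_3\}$ on $\{-1,1\}^3$. The solutions of a parity constraint are pairwise independent, so instances with distinct indices have relaxation value $1$. Dense instances with random signs have optimum near $0$. The optimal error is therefore $1$, which is achieved by ignoring the data and releasing fair coins.

*Complete three-way binary tables.* Parity events show that the total variation error is at least $1/2$. Zwick (1998, 2002) gives a $1/2$-approximation for arbitrary Boolean constraints on three variables, and its additive loss is at most $1/2$. Using it in the proof of Theorem 3.3(a) shows that the optimal error is exactly $1/2$.

## 7 Discussion

We have determined how accurately an efficient private synthesizer can preserve marginals of fixed order. For the pairwise statistics commonly used to fit Gaussian copulas, the copula itself attains the limit. A more flexible efficient model cannot improve its worst-case guarantee. The attack also identifies the harm: a synthesizer that beats the limit on the hard datasets reveals the secret message of some individual.

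The noisy statistics in Section 3.1 have vanishing error on every dataset. The constant loss arises only when they are converted into records. This supports publishing such statistics, with noise-aware intervals like those of Wang et al. (2026), alongside any synthetic file.

Our lower bounds are asymptotic and concern worst-case data. They require very large $p$, and they do not rule out better methods for particular populations. For complete two-way tables with unrestricted margins, Theorem 3.3 characterizes the optimal error, but we do not have a closed form. Whether a Gaussian copula attains it there, or for nominal variables, remains open.
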